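\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\hole}{\Box}
\newcommand{\Nat}{\mathbb N}
\newcommand{\dfs}{<_{\mathrm{dfs}}}
\newcommand{\BS}[1]{\mathcal B\Sigma_{#1}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\piece}{\preceq}
\newcommand{\emb}{\trianglelefteq}
\newcommand{\bin}[3]{#1\langle #2,#3\rangle}

\title{Tree languages definable by boolean combinations\\ of $\Sigma_2$ sentences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that one can decide whether a regular language of finite trees is
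definable by a boolean combination of $\Sigma_2$ sentences, and more generally
whether such a combination separates two regular languages. This goes one level
above the theorem of Boja\'nczyk, Segoufin and Straubing on piecewise testable
tree languages. We also decide separation for $\Sigma_2$ and definability in
$\Delta_3$.
\end{abstract}

\section{Introduction}

First-order sentences can be classified by their number of quantifier blocks. A
$\Sigma_n$ sentence has $n$ blocks, the first one existential, and a $\Pi_n$
sentence is the negation of a $\Sigma_n$ sentence. We write $\BS n$ for the
boolean combinations of $\Sigma_n$ sentences, and $\Delta_n$ for the properties
that are both $\Sigma_n$ and $\Pi_n$. Two algorithmic questions are attached to
each class. \emph{Membership} asks whether a given regular language is definable
in the class. \emph{Separation} asks whether some language of the class contains
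one given regular language and avoids another. Membership is the case of
separation where the two languages are complements.

For words, Simon~\cite{simon} decided membership for $\BS1$, the class of
piecewise testable languages. The next boolean level resisted for about forty
years. Place and Zeitoun decided membership~\cite{pz19} and then
separation~\cite{pz21} for $\BS2$. The highest levels reached so far are
$\Sigma_3$ for separation~\cite{place}, and $\BS3$ and $\Sigma_4$ for
membership~\cite{pz26,place}.

For trees, progress stopped earlier. Boja\'nczyk, Segoufin and
Straubing~\cite{bss} characterized $\BS1$ by an identity on the syntactic forest
algebra, and so decided its membership problem. Goubault-Larrecq and
Schmitz~\cite{gs} decided separation by piecewise testable languages of ranked
trees. Boja\'nczyk and Segoufin~\cite{bs} decided membership for $\Delta_2$. They
noted that no decidable characterization was known for $\Sigma_n$ with $n\ge2$,
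and we know of none obtained since.

In this paper we settle the second level for trees and forests, over the
signature of the main theorem of~\cite{bss}. We show that separation, and hence
membership, is decidable for $\Sigma_2$, $\Pi_2$ and $\BS2$. We also characterize
$\Delta_{n+1}$, for every $n\geq 1$, by an identity that refers to separation for
$\BS n$. This decides membership for $\Delta_3$. We do not decide $\Sigma_3$ or
the classes above it, and we give no complexity bound.

The proofs for words use factorization forests. We use instead the regular cost
functions of Colcombet and L\"oding~\cite{cl}. Inseparability by $\BS2$ amounts to
the existence of arbitrarily long alternating chains, and these are described by
a greatest fixpoint. Both ideas come from the word case~\cite{pz19,pz21}; at the
first level the chains are the zigzags of~\cite{cmm}. The new step is to express
the fixpoint through finitely many functions that can only grow when nodes are
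added to a forest. We prove that \emph{every} such function is a regular cost
function. The fixpoint therefore has a finite description, which an algorithm
can guess and check.

Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:cost} treats cost
functions. Section~\ref{sec:main} contains the main result, on $\BS2$.
Section~\ref{sec:delta} deals with $\Delta_{n+1}$. Section~\ref{sec:var} covers
$\Sigma_2$, the first level, unordered forests and tree languages, and
Section~\ref{sec:concl} discusses what remains open.

\section{Notation}\label{sec:notation}

\paragraph{Forests, contexts and pieces.}
We follow the notation of~\cite{bss}. Forests are finite, ordered, unranked and
labeled by a finite alphabet $A$. The empty forest is $0$, concatenation is
$s+t$, and $as$ is the tree with root $a$ above the forest $s$. A \emph{context}
is a forest over $A\cup\{\hole\}$ in which $\hole$ labels exactly one node, a leaf
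called the hole. Substituting a forest or context $t$ for the hole of $p$ gives
$pt$. An \emph{object} is a forest or a context; these are the two \emph{sorts}.
A language is a set of objects of one sort, and complements are taken within that
sort.

For a set $Y$ of nodes of an object $t$, we obtain $t[Y]$ by deleting the other
nodes, a deleted node being replaced by the sequence of its children. The hole is
never deleted. We call $t[Y]$ a \emph{piece} of $t$ and write $t[Y]\piece t$.

\paragraph{Logic.}
An object is a structure with label predicates, the strict ancestor order $<$ and
the depth-first order $\dfs$. Its pieces are induced substructures. The classes
$\Sigma_0=\Pi_0$ consist of the quantifier-free formulas, $\Sigma_{n+1}$ is the
closure of $\Pi_n$ under $\exists,\wedge,\vee$, and $\Pi_{n+1}$ is defined dually.
We use the same names for the classes of languages so defined.

\paragraph{Forest algebras.}
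A forest algebra~\cite{bw} consists of a monoid $H$ of forest types and a monoid
$V$ of context types acting faithfully on $H$. It interprets concatenation and
substitution. Given finitely many regular forest languages, one can compute a
morphism $\alpha$ onto a finite forest algebra $(H,V)$ such that each of them has
the form $\alpha^{-1}(F)$. We fix such an $\alpha$ and let $M$ be the disjoint
union of $H$ and $V$. The \emph{type} of an object $t$ is $\alpha(t)\in M$. A
\emph{sorted set} is a nonempty subset of $H$ or of $V$.

\paragraph{The binary encoding.}
The nodes of an object also form a binary tree, in which the left child of a node
is its first child and the right child is its next sibling. Thus the binary tree
$\bin a{t_1}{t_2}$ encodes $at_1+t_2$, and the empty tree encodes $0$. We write
$x\sqsubseteq y$ when $y$ is in the binary subtree of $x$. The \emph{meet} of two
nodes is their closest common ancestor for $\sqsubseteq$.

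\paragraph{Closed sets and gaps.}
A set $X$ of nodes of $t$ is \emph{closed} if it is closed under meets and
contains the hole, if there is one. Any $k$ nodes lie in a closed set of size at
most $2k+1$. The \emph{gaps} of a closed set $X$ are the connected components left
when $X$ is removed from the binary encoding. There are at most $2|X|+1$ of them.
At most one node of $X$ lies immediately below a gap, since the meet of two such
nodes would be in the gap. If there is none, the gap encodes a forest. Otherwise
it encodes a context, with the hole at the position of that node.

If the gaps are $g_1,\ldots,g_m$, then $t=\tau(g_1,\ldots,g_m)$ for a forest
algebra term $\tau$, read off the encoding, in which each variable occurs once and
the letters are the nodes of $X$. We call $\tau$ \emph{the term of $X$}. For
example, in $a(b+ce+f)+d$ the set $\{c\}$ has gaps $a(b+\hole)+d$, $e$ and $f$,
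and its term is $z_1(cz_2+z_3)$. The term can be evaluated on any objects or types
of the right sorts, and elementwise on sets of types. The next fact holds because
$\alpha$ and deletion of nodes both commute with the operations.

\begin{fact}\label{fact:term}
Let $g_1,\ldots,g_m$ be any objects of the right sorts. The type of
$\tau(g_1,\ldots,g_m)$ is $\tau(\alpha(g_1),\ldots,\alpha(g_m))$. Its pieces that
keep the nodes of $X$ are exactly the objects $\tau(g'_1,\ldots,g'_m)$ with
$g'_i\piece g_i$ for all $i$.
\end{fact}

\paragraph{The problem.}
A sorted set $T$ is \emph{$\BS n$-pointlike} if every finite partition of the
objects of its sort into $\BS n$ languages has a block $K$ with
$T\subseteq\alpha(K)$.

\begin{fact}\label{fact:sep}
The languages $\alpha^{-1}(F_1)$ and $\alpha^{-1}(F_2)$ are separable in $\BS n$
if and only if no set $\{v_1,v_2\}$ with $v_1\in F_1$ and $v_2\in F_2$ is
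$\BS n$-pointlike.
\end{fact}

Indeed, a separator and its complement form a partition that refutes all these
sets. Conversely, take a common refinement of partitions refuting them; the blocks
that meet $\alpha^{-1}(F_1)$ form a separator. Our goal is thus to decide which
sets are $\BS2$-pointlike.

\section{Cost functions}\label{sec:cost}

\paragraph{Cost monadic logic.}
We consider functions with values in $\Nat\cup\{\infty\}$. A function that takes
the value $\infty$ counts as unbounded. Write $f\lesssim g$ if $f$ is bounded on
every set on which $g$ is bounded. Equivalently, for each $k$ there is $N$ such
that $f(t)>N$ implies $g(t)>k$. Write $f\approx g$ if $f\lesssim g\lesssim f$.

\emph{Cost MSO} extends monadic second-order logic by atoms $|X|\le N$, which may
only occur positively, where $N$ is a single numerical parameter. A sentence
defines the function that maps a structure to the least $N$ for which the sentence
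holds, or to $\infty$ if there is none. A function is \emph{regular} if it is
$\approx$-equivalent to one defined in this way. We evaluate cost MSO on binary
encodings, with explicit leaves for the empty subtrees.

\begin{theorem}[Colcombet and L\"oding~\cite{cl}]\label{thm:cl}
Given cost MSO sentences defining functions $f$ and $g$ on finite binary trees,
one can decide whether $f\lesssim g$.
\end{theorem}

Taking $g=0$ decides boundedness. Both tests can be restricted to a regular
language, by giving the functions the value $0$ outside it.

\paragraph{Monotone functions.}
A function $f$ on objects of one sort is \emph{monotone} if $s\piece t$ implies
$f(s)\le f(t)$. The rest of this section proves the following theorem, in which
$f$ need not even be computable.

\begin{theorem}\label{thm:mono}
Every monotone function on forests, or on contexts, is regular.
\end{theorem}

The proof describes $f$ by the minimal ideals on which it is unbounded. Ideals of
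trees are the main tool of~\cite{gs}. The description of a monotone parameter by
finitely many obstructions is studied for graphs in~\cite{ppt}, and cost automata
are applied to downward closures of tree languages in~\cite{bccp}.

\paragraph{Ideals.}
Let $\emb$ be homeomorphic embedding of binary trees: the least order that is
compatible with the operations $\bin a\cdot\cdot$ and satisfies $0\emb t$ and
$t_1,t_2\emb\bin a{t_1}{t_2}$. It is a well-quasi-order by Kruskal's
theorem~\cite{kruskal}. Since $s\emb t$ implies $s\piece t$, the piece relation is
a well-quasi-order as well.

An \emph{ideal} is a nonempty, downward closed, directed set. We use three
standard facts about well-quasi-orders. Every downward closed set is a finite
union of ideals. Inclusion of downward closed sets is well founded. The ideals of
a product are the products of ideals.

Let $I$ be an ideal for $\emb$ and $a$ a letter. The set
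$\{(t_1,t_2):\bin a{t_1}{t_2}\in I\}$ is downward closed, so it is a finite union
of products $J_1\times J_2$ of ideals. Fix such a union, and call the triples
$(a,J_1,J_2)$ the \emph{rules} of $I$. Note that $J_1,J_2\subseteq I$. By
well-foundedness and K\"onig's lemma, only finitely many ideals are reachable from
$I$ by following rules.

The next lemma is known from the theory of better-quasi-orders. We give a direct
proof by the minimal bad sequence argument of Nash-Williams~\cite{nw}.

\begin{lemma}\label{lem:ideals}
The ideals for $\emb$ are well-quasi-ordered by inclusion.
\end{lemma}

\begin{proof}
Call an infinite sequence \emph{bad} if no term is included in a later one.
Suppose there is a bad sequence, and choose one, $I_0,I_1,\ldots$, in which each
$I_n$ is minimal given the earlier terms. Let $\mathcal J$ be the set of ideals
strictly included in some $I_n$.

The set $\mathcal J$ is well-quasi-ordered. Otherwise take a bad sequence
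$J_0,J_1,\ldots$ with $J_m\subsetneq I_{n(m)}$. After dropping a prefix, we may
assume that $n(0)$ is the least of the $n(m)$. Then
$I_0,\ldots,I_{n(0)-1},J_0,J_1,\ldots$ is bad, against the choice of $I_{n(0)}$.

In the rules of $I_n$, replace each occurrence of $I_n$ by a new symbol $*$,
comparable only to itself. The rules now lie in the product of the alphabet,
ordered by equality, with $(\mathcal J\cup\{*\})^2$. This is a well-quasi-order. By
Higman's lemma~\cite{higman}, there are $i<j$ such that every rule of $I_i$ is
below some rule of $I_j$.

We show by induction on $t$ that $t\in I_i$ implies $t\in I_j$, a contradiction.
This is clear for $t=0$. Let $t=\bin a{t_1}{t_2}\in I_i$. Take a rule
$(a,J_1,J_2)$ of $I_i$ with $t_1\in J_1$ and $t_2\in J_2$, and a rule
$(a,J'_1,J'_2)$ of $I_j$ above it. If $J_l=I_i$, then $J'_l=I_j$, and $t_l\in J'_l$
by induction. Otherwise $J_l\subseteq J'_l$. In both cases $t_l\in J'_l$, so
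$t\in I_j$.
\end{proof}

We now measure how much of an ideal $I$ embeds in a tree. Let $U_0(I)$ be the set
of all binary trees. Let $t\in U_{n+1}(I)$ if, for every rule $(a,J_1,J_2)$ of $I$,
the tree $t$ has a subtree $\bin a{t_1}{t_2}$ with $t_1\in U_n(J_1)$ and
$t_2\in U_n(J_2)$. By induction, these sets are upward closed and decrease with
$n$. Let $h_I(t)$ be the least $n$ with $t\notin U_n(I)$, or $\infty$ if there is
none.

\begin{lemma}\label{lem:hI}
Let $I$ be an ideal.
\begin{enumerate}
\item Each $U_n(I)$ intersects $I$.
\item Every tree of $I$ of height at most $n$ embeds in every tree of $U_n(I)$.
\item The function $h_I$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) and (2) by induction on $n$, for all ideals at once. The case $n=0$
is trivial, the empty tree being the only one of height $0$. For (1), choose for
each rule $(a,J_1,J_2)$ trees $t_l\in U_n(J_l)\cap J_l$. The finitely many trees
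$\bin a{t_1}{t_2}$ lie in $I$, so they have an upper bound in $I$, and this bound
is in $U_{n+1}(I)$. For (2), a tree $\bin a{s_1}{s_2}$ of $I$ is covered by some
rule, and we apply the induction hypothesis to $s_1$ and $s_2$.

For (3), consider the following game on $t$. A position is a pair $(J,u)$, where
$J$ is reachable from $I$ and $u$ is an occurrence of a subtree of $t$. The game
starts at $(I,t)$. Refuter picks a rule $(a,J_1,J_2)$ of $J$. Prover picks a node
of $u$ labeled $a$, with subtrees $u_1,u_2$. Refuter then moves to $(J_1,u_1)$ or
to $(J_2,u_2)$. A player who cannot move loses. By the definition of $U_n$, we have
$h_J(u)\le N+1$ exactly when Refuter can win from $(J,u)$ while allowing Prover at
most $N$ moves.

Refuter can play optimally without memory. If $h_J(u)=n$ is finite, he picks a
rule witnessing $u\notin U_n(J)$, and then the side that minimizes $h_{J_l}(u_l)$.
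The value then drops in each round. A memoryless strategy is a labeling of $t$ by
a fixed finite set, and a partial play is a labeled chain of nodes. So cost MSO can
say that there is a memoryless strategy under which every partial play avoids the
ideals without rules and has at most $N$ moves of Prover. This sentence defines
$h_I-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
A monotone function on contexts extends to a monotone function on all forests over
$A\cup\{\hole\}$: take its maximum over the pieces that are contexts, or $0$ if
there are none. So we may assume that $f$ is defined on all binary trees and is
monotone for $\emb$.

By Lemma~\ref{lem:ideals}, among the ideals on which $f$ is unbounded there are
finitely many minimal ones, $I_1,\ldots,I_r$, and every such ideal includes one of
them. Let $h=\max_i h_{I_i}$, with $h=0$ if $r=0$. This function is regular by
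Lemma~\ref{lem:hI}(3). We show that $f\approx h$.

Fix $n$, and choose $s_i\in I_i$ with $f(s_i)>n$. If $f(t)\le n$, then no $s_i$
embeds in $t$. By Lemma~\ref{lem:hI}(2), $h(t)$ is at most the largest height of an
$s_i$. Hence $h\lesssim f$.

Conversely, the set $\{t:h(t)\le n\}$ is the complement of $\bigcup_iU_n(I_i)$. It
is downward closed, so it is a finite union of ideals. By Lemma~\ref{lem:hI}(1),
none of these ideals includes an $I_i$, so $f$ is bounded on each of them. Hence
$f\lesssim h$.
\end{proof}

\section{Boolean combinations of $\Sigma_2$ sentences}\label{sec:main}

Let $f=(f_T)$ be a family of functions indexed by the sorted sets, where $f_T$ is
defined on the objects of the sort of $T$. Let $X$ be a closed set in an object,
with term $\tau$ and gaps $g_1,\ldots,g_m$. We say that $X$ is \emph{$k$-good} for
$f$ and $T$ if there are sorted sets $T_1,\ldots,T_m$, of the sorts of the gaps,
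such that
\[
T\subseteq\tau(T_1,\ldots,T_m)\qquad\text{and}\qquad f_{T_i}(g_i)>k\quad\text{for all }i.
\]
Define a function $\Phi_T(f)$ by declaring that $\Phi_T(f)(t)>k$ if and only if
\begin{quote}
for every $v\in T$, the object $t$ has a piece of type $v$ in which every closed
set of size at most $k$ is $k$-good for $f$ and $T$.
\end{quote}
The condition becomes stronger as $k$ grows, so this determines a value in
$\Nat\cup\{\infty\}$.

\begin{definition}
A \emph{certificate} is a family $f=(f_T)$ of functions defined by cost MSO
sentences such that $f_T\lesssim\Phi_T(f)$ for every sorted set $T$.
\end{definition}

Our main result is the following characterization.

\begin{theorem}\label{thm:main}
A sorted set $T$ is $\BS2$-pointlike if and only if there is a certificate $f$ in
which $f_T$ is unbounded.
\end{theorem}

\begin{corollary}\label{cor:main}
It is decidable whether a sorted set is $\BS2$-pointlike. Hence separation and
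membership for $\BS2$ are decidable for regular forest languages.
\end{corollary}

\begin{proof}
From sentences for $f$ we can compute a cost MSO sentence for $\Phi_T(f)$. Indeed,
$\Phi_T(f)(t)\le N$ says the following.
\begin{quote}
For some $v\in T$ and every $Y$ with $\alpha(t[Y])=v$, there is a closed set $X$ in
$t[Y]$ with $|X|\le N$ such that, whenever $T\subseteq\tau(T_1,\ldots,T_m)$, some
gap satisfies $f_{T_i}(g_i)\le N$.
\end{quote}
The encodings of $t[Y]$ and of its gaps are MSO-definable from $Y$, $X$ and a node
of the gap. An assignment of types or sorted sets to the gaps is a labeling of the
nodes, and MSO can evaluate $\tau$ bottom-up. The condition $f_{T_i}(g_i)\le N$ is
the sentence for $f_{T_i}$ interpreted in the gap. All occurrences of $N$ are
positive.

By Theorem~\ref{thm:cl}, we can therefore check whether a family of sentences is a
certificate with $f_T$ unbounded. We can also check whether a finite list of $\BS2$
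sentences defines a partition refuting that $T$ is pointlike, since MSO is
decidable on finite trees. Enumerate both kinds of witnesses in parallel. By
Theorem~\ref{thm:main}, exactly one search succeeds. The second claim follows from
Fact~\ref{fact:sep}.
\end{proof}

Section~\ref{sec:alt} describes pointlike sets by alternating sequences of pieces.
Sections~\ref{sec:corr} and~\ref{sec:compl} then prove the two implications of
Theorem~\ref{thm:main}.

\subsection{Alternating pieces}\label{sec:alt}

For a language $K$, let $\cl_k(K)$ be the set of objects $t$ in which every set of
at most $k$ nodes is included in some $Y$ with $t[Y]\in K$. The operator $\cl_k$ is
extensive, monotone and idempotent, and $\cl_{k+1}(K)\subseteq\cl_k(K)$. The
following lemma is a form of the generalized \L o\'s--Tarski theorem of Sankaran,
Adsul and Chakraborty~\cite{sac}.

\begin{lemma}\label{lem:cl}
Every language $\cl_k(K)$ is in $\Pi_2$. If $P$ is in $\Pi_2$, then $\cl_k(P)=P$
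for all large $k$.
\end{lemma}

\begin{proof}
For $j\le k$, consider objects with $j$ marked nodes, not necessarily distinct,
and record the marks in the labels. Those having a piece in $K$ that keeps the
marks form an upward closed set. This set has finitely many minimal elements, so a
$\Sigma_1$ formula $\psi_j(x_1,\ldots,x_j)$ defines it. Then $\cl_k(K)$ is defined
by $\psi_0\wedge\forall x_1\cdots x_k\,\psi_k$.

The language $P$ is defined by a positive boolean combination of sentences
$\forall\bar x\,\psi$ with $\psi$ in $\Sigma_1$. Let $k$ be at least the total
number of universal variables, and let $t\notin P$. Choose a counterexample
$\bar x$ for each of these sentences that fails in $t$. They all still fail in
every piece that keeps the chosen nodes. No such piece is in $P$, so
$t\notin\cl_k(P)$.
\end{proof}

For a word $w$ over $H$ or over $V$, define a language $D_k(w)$ of the
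corresponding sort. The language $D_k(\varepsilon)$ contains all objects of that
sort, and
\[
D_k(vw)=\cl_k\bigl(\alpha^{-1}(v)\cap D_k(w)\bigr).
\]
Thus $t\in D_k(v_1v_2\cdots)$ when, however $k$ nodes are marked, one can pass to a
piece of type $v_1$ that keeps them, then after a new marking to a piece of type
$v_2$, and so on. Each $D_k(w)$ is fixed by $\cl_k$, and
$D_{k+1}(w)\subseteq D_k(w)$. Also $D_k(vw)\subseteq\cl_k(D_k(w))=D_k(w)$. By
induction, this gives
\begin{equation}\label{eq:subword}
D_k(w)\subseteq D_k(w')\qquad\text{whenever $w'$ is a subsequence of $w$.}
\end{equation}
For a sorted set $T$, put
\[
c_T(t)=\sup\{k:\text{for every $w\in T^*$ with $|w|\le k$, some piece of $t$ is in $D_k(w)$}\}.
\]
The set of such $k$ is an initial segment of $\Nat$. The function $c_T$ is
monotone.

\begin{proposition}\label{prop:chains}
A sorted set $T$ is $\BS2$-pointlike if and only if $c_T$ is unbounded.
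\end{proposition}

\begin{proof}
Let $u$ be a word listing the elements of $T$.

Suppose that $c_T<k$ everywhere. Then $D_k(u^k)$ is empty, because
by~\eqref{eq:subword} any member $t$ would satisfy $c_T(t)\ge k$. So the languages
$D_k(w)\setminus D_k(vw)$, where $vw$ ranges over the nonempty suffixes of $u^k$,
partition the objects. They are in $\BS2$ by Lemma~\ref{lem:cl}. The block
$D_k(w)\setminus D_k(vw)$ has no object of type $v$. Hence $T$ is not pointlike.

Suppose now that $c_T$ is unbounded. Consider a partition whose blocks are boolean
combinations of $\Pi_2$ languages $P_1,\ldots,P_m$, and let
$\pi(t)=\{i:t\in P_i\}$. Write $u^{m+1}=v_1\cdots v_\ell$. Choose $k$ so large that
$\cl_k$ fixes every union of the $P_i$. Since $c_T$ is unbounded, there is
$t_0\in D_k(v_1\cdots v_\ell)$.

Given $t_{j-1}\in D_k(v_j\cdots v_\ell)$, let $Q$ be the union of the $P_i$ with
$i\notin\pi(t_{j-1})$. As $t_{j-1}\notin Q=\cl_k(Q)$, the language
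$\alpha^{-1}(v_j)\cap D_k(v_{j+1}\cdots v_\ell)$ is not included in $Q$. Choose
$t_j$ in this language and outside $Q$. Then $\pi(t_j)\subseteq\pi(t_{j-1})$.

At most $m$ of these inclusions are strict. So $\pi(t_j)$ is constant along one of
the $m+1$ copies of $u$. The corresponding objects lie in one block and have all
the types in $T$.
\end{proof}

Below, a term $\tau$ is applied letter by letter to words $w_1,\ldots,w_m$ of a
common length. The result is a word $\tau(w_1,\ldots,w_m)$ of that length.

\subsection{Correctness of certificates}\label{sec:corr}

\begin{lemma}\label{lem:compose}
Let $\tau$ be the term of a closed set, and let $w_1,\ldots,w_m$ have equal length.
If $g_i\in D_k(w_i)$ for all $i$, then
$\tau(g_1,\ldots,g_m)\in D_k(\tau(w_1,\ldots,w_m))$.
\end{lemma}

\begin{proof}
We use induction on the length, the empty case being trivial. Write $w_i=v_iw'_i$,
and let $Z$ be a set of at most $k$ nodes of $\tau(g_1,\ldots,g_m)$. Each $g_i$ has
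a piece $g'_i\in\alpha^{-1}(v_i)\cap D_k(w'_i)$ that keeps the nodes of $Z$ lying
in $g_i$. By Fact~\ref{fact:term}, $\tau(g'_1,\ldots,g'_m)$ is a piece that keeps
$Z$ and has type $\tau(v_1,\ldots,v_m)$. It is in $D_k(\tau(w'_1,\ldots,w'_m))$ by
induction.
\end{proof}

Together with Proposition~\ref{prop:chains}, the next proposition gives the ``if''
part of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:sound}
If $f$ is a certificate, then $f_T\lesssim c_T$ for every $T$.
\end{proposition}

\begin{proof}
Fix $k$. We construct numbers $N_j$ with the following property, for all $T$ at
once: if $f_T(t)>N_j$ and $w\in T^j$, then some piece of $t$ is in $D_k(w)$. This
suffices, because $f_T(t)>\max(N_0,\ldots,N_k)$ then implies $c_T(t)\ge k$.

Take $N_0=0$. Given $N_j$, let $k'=\max(N_j,2k+1)$. Since $f$ is a certificate,
there is $N_{j+1}$ such that $f_T(t)>N_{j+1}$ implies $\Phi_T(f)(t)>k'$, for all
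$T$. Consider such a $t$, and let $v\in T$ and $w\in T^j$. Then $t$ has a piece $q$
of type $v$ in which all closed sets of size at most $k'$ are $k'$-good.

Let $Z$ be a set of at most $k$ nodes of $q$. Extend it to a closed set $X$ of size
at most $2k+1$, with term $\tau$ and gaps $g_1,\ldots,g_m$. Let $T_1,\ldots,T_m$
witness that $X$ is $k'$-good. As $T\subseteq\tau(T_1,\ldots,T_m)$, we can write
$w=\tau(w_1,\ldots,w_m)$ with $w_i\in T_i^j$. As $f_{T_i}(g_i)>N_j$, each $g_i$ has
a piece $g'_i\in D_k(w_i)$. By Lemma~\ref{lem:compose}, $\tau(g'_1,\ldots,g'_m)$ is
in $D_k(w)$, and it is a piece of $q$ that keeps $Z$.

Since $Z$ was arbitrary, $q\in\cl_k(D_k(w))=D_k(w)$. Since $q$ has type $v$, it is
in $D_k(vw)$.
\end{proof}

\subsection{Completeness of certificates}\label{sec:compl}

We need a converse to Lemma~\ref{lem:compose}, with a loss in the parameter. It
plays the role of the weak concatenation principle of~\cite{pz21}.

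\begin{lemma}\label{lem:decompose}
Let $\tau$ be the term of a closed set $X$ with $m$ gaps, and let
$K\ge|X|+mk|M|^\ell$. Suppose that $|w|\le\ell$ and
$\tau(g_1,\ldots,g_m)\in D_K(w)$. Then there are words $w_1,\ldots,w_m$ of length
$|w|$ such that $w=\tau(w_1,\ldots,w_m)$ and $g_i\in D_k(w_i)$ for all $i$.
\end{lemma}

\begin{proof}
We use induction on $|w|$, for arbitrary objects $g_i$. The empty word is trivial,
so let $w=vw'$. Consider an index $i$ and a word $eu$ of length $|w|$, with first
letter $e$, such that $g_i\notin D_k(eu)$. Choose a set $Z_{i,eu}$ of at most $k$
nodes of $g_i$ such that no piece of $g_i$ keeping them is in
$\alpha^{-1}(e)\cap D_k(u)$. We may leave out the hole of $g_i$, which is always
kept. Let $Z$ be the union of $X$ and all these sets. Then $|Z|\le K$.

Some piece of $\tau(g_1,\ldots,g_m)$ that keeps $Z$ has type $v$ and lies in
$D_K(w')$. By Fact~\ref{fact:term} it is $\tau(g'_1,\ldots,g'_m)$, with
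$g'_i\piece g_i$. By induction, $w'=\tau(w'_1,\ldots,w'_m)$ with
$g'_i\in D_k(w'_i)$. Put $w_i=\alpha(g'_i)\,w'_i$, so that
$w=\tau(w_1,\ldots,w_m)$. If $g_i$ were not in $D_k(w_i)$, then $Z_{i,w_i}$ would
have been chosen, and the piece $g'_i$ would contradict that choice.
\end{proof}

\begin{proposition}\label{prop:complete}
The family $c=(c_T)$ satisfies $c_T\lesssim\Phi_T(c)$ for every $T$.
\end{proposition}

\begin{proof}
Fix $T$ and $k$, and let $u$ list the elements of $T$. Put
\[
R=(k+1)\,|M|^{|T|(2k+1)},\qquad \ell=R\,|T|,\qquad
K=\ell+1+k+(2k+1)(k+1)|M|^\ell .
\]
We show that $c_T(t)\ge K$ implies $\Phi_T(c)(t)>k$. Let $v\in T$. Some piece of $t$
is in $D_K(vu^R)$, so $t$ has a piece $q$ of type $v$ in $D_K(u^R)$.

Let $X$ be a closed set in $q$ of size at most $k$, with term $\tau$ and gaps
$g_1,\ldots,g_m$, where $m\le2k+1$. Lemma~\ref{lem:decompose}, applied with $k+1$,
gives words $w_i$ such that
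\[
u^R=\tau(w_1,\ldots,w_m)\qquad\text{and}\qquad g_i\in D_{k+1}(w_i).
\]
Cut each $w_i$ into $R$ blocks of length $|T|$. Each of the $R$ block positions
gives an $m$-tuple of blocks. By the choice of $R$, some tuple $(u_1,\ldots,u_m)$
occurs at least $k+1$ times. Let $T_i$ be the set of letters of $u_i$.

From $\tau(u_1,\ldots,u_m)=u$ we get $T\subseteq\tau(T_1,\ldots,T_m)$. Every word
over $T_i$ of length at most $k+1$ is a subsequence of $w_i$, so $c_{T_i}(g_i)>k$
by~\eqref{eq:subword}. Hence $X$ is $k$-good for $c$ and $T$.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{thm:main}]
Each $c_T$ is monotone. By Theorem~\ref{thm:mono}, there is a family $f$ defined in
cost MSO with $f_T\approx c_T$ for all $T$. Given $k$, choose $k'\ge k$ such that
$c_T(t)>k'$ implies $f_T(t)>k$ for all $T$ and $t$. Then $\Phi_T(c)(t)>k'$ implies
$\Phi_T(f)(t)>k$. With Proposition~\ref{prop:complete}, this gives
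\[
f_T\lesssim c_T\lesssim\Phi_T(c)\lesssim\Phi_T(f).
\]
So $f$ is a certificate. If $T$ is pointlike, then $c_T$ is unbounded by
Proposition~\ref{prop:chains}, and so is $f_T$.
\end{proof}

\section{Languages definable in $\Delta_{n+1}$}\label{sec:delta}

We now use pointlike sets of contexts to decide a class above $\BS2$. As usual,
$\omega\geq1$ is such that $v^\omega$ is idempotent for all $v\in V$.

\begin{theorem}\label{thm:delta}
Let $n\ge1$, and let $\alpha$ be the syntactic morphism of a regular forest
language $L$. Then $L$ is in $\Delta_{n+1}$ if and only if
\begin{equation}\label{eq:delta}
v^\omega wv^\omega=v^\omega
\end{equation}
for all $v,w\in V$ such that $\{v,w\}$ is $\BS n$-pointlike.
\end{theorem}

With Corollary~\ref{cor:main}, this gives:

\begin{corollary}
Membership for $\Delta_3$ is decidable for regular forest languages.
\end{corollary}

For words, the corresponding reduction is in~\cite{pz19}, and the use of locally
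trivial semigroups below goes back to~\cite{pst}. For forests, the case $n=1$ is
a variant of the main theorem of~\cite{bs}, where~\eqref{eq:delta} is required
when $w$ is a piece of $v$.

Write $s\equiv_kt$ if $s$ and $t$ have the same sort and satisfy the same
$\Sigma_n$ sentences of quantifier rank at most $k$. In contexts we let a constant
name the hole, which does not change the classes of languages. This equivalence
has finitely many classes, each in $\BS n$. We use the standard composition
property given by Ehrenfeucht--Fra\"iss\'e games. The relation $\equiv_k$ is
compatible with the operations on objects. Moreover, if $p\equiv_kq$, then $rps$
and $rqs$ satisfy the same $\Pi_n$ formulas of rank at most $k$ with parameters in
$r$ and $s$. The game argument applies because the atomic relations between a node
of $p$ and an outside node depend only on the outside node and on the relations of
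the first node to the hole of $p$.

\subsection{Correctness of the identity}

Suppose that $L$ and its complement are in $\Sigma_{n+1}$. Each is defined by a
disjunction of sentences $\exists\bar x\,\psi$ with $\psi$ in $\Pi_n$. Let $k$
bound the lengths of the $\bar x$ and the ranks of the $\psi$. If $\{v,w\}$ is
pointlike, there are contexts $p\equiv_kq$ of types $v$ and $w$.

Let $N=(k+2)\omega+1$, and suppose that $rp^Ns\in L$, with witnesses $\bar x$. Among
the copies of $p$ at positions $\omega+1,2\omega+1,\ldots,(k+1)\omega+1$, one
contains no witness. Replacing it by $q$ gives a forest of $L$ of type
$\alpha(r)v^\omega wv^\omega\alpha(s)$. The same argument applies to the complement
of $L$. As $\alpha$ is syntactic, $v^\omega wv^\omega=v^N=v^{\omega+1}$. Finally
$v^{\omega+1}=v^\omega$, because the syntactic algebra of a first-order definable
language is aperiodic (see~\cite{bs}).

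\subsection{Completeness of the identity}

Assume~\eqref{eq:delta}. Choose $k$ so that $\equiv_k$ refines a refuting partition
for each pair in $V$ that is not pointlike. Then $p\equiv_kq$ implies that
$\{\alpha(p),\alpha(q)\}$ is pointlike. Let $d=|V|+1$.

\begin{lemma}\label{lem:lt}
Let $E$ be a $\equiv_k$-class of contexts with $EE\subseteq E$. For
$b_1,\ldots,b_{2d+1}\in E$, the type of $b_1\cdots b_{2d+1}$ does not depend on
$b_{d+1}$.
\end{lemma}

\begin{proof}
The set $S=\alpha(E)$ is a semigroup. By~\eqref{eq:delta}, $eze=e$ for all $z\in S$
and all idempotents $e\in S$. So for idempotents $e,e'\in S$ and any $z\in S$,
\[
eze'=ez(e'ee')=(eze'e)e'=ee'.
\]
A product of $d$ elements of $S$ has two equal prefixes. It can therefore be
written $xey$, with $e\in S$ idempotent and $x,y\in S\cup\{\hole\}$. The type in
question is thus $xey\,\alpha(b_{d+1})\,x'e'y'=xee'y'$.
\end{proof}

Call a closed set in a forest $s$ \emph{safe} if replacing its gaps by
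$\equiv_k$-equivalent objects always gives a forest of type $\alpha(s)$. The set of
all nodes is safe, since it has no gaps.

\begin{lemma}\label{lem:safe}
There is a constant $B$ such that every forest has a safe set of size at most $B$.
\end{lemma}

\begin{proof}
Let $X$ be a safe set of least size in $s$, and suppose that it is large. Under
$\sqsubseteq$, a closed set is a tree with at most two children per node, so $X$
contains a long chain. Two nodes $x\sqsubset y$ of the chain delimit a context: the
binary subtree of $x$, with that of $y$ replaced by the hole. Color the pair by the
$\equiv_k$-class of this context. By Ramsey's theorem, if $|X|$ exceeds a bound
independent of $s$, there is a monochromatic subchain of $4d+3$ nodes. Its color
$E$ satisfies $EE\subseteq E$. Keep every second node, obtaining
$y_0\sqsubset\cdots\sqsubset y_{2d+1}$. Then
\[
s=r\,b_1\cdots b_{2d+1}\,t,
\]
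where $b_i\in E$ is delimited by $y_{i-1}$ and $y_i$.

Let $y$ be the binary child of $y_d$ with $y\sqsubseteq y_{d+1}$. Obtain $X'$ from
$X$ by removing all nodes $x$ with $y\sqsubseteq x$ and $y_{d+1}\not\sqsubseteq x$.
The set $X'$ is closed and contains every $y_i$. It is smaller than $X$, because we
skipped a node of the chain between $y_d$ and $y_{d+1}$. Each gap of $X'$ lies
inside one of the displayed factors, and those outside $b_{d+1}$ are also gaps of
$X$.

Replacing the gaps of $X'$ by equivalent objects gives a forest
$r'b'_1\cdots b'_{2d+1}t'$ with all $b'_i\in E$. By Lemma~\ref{lem:lt}, its type is
unchanged if we put $b_{d+1}$ back in place of $b'_{d+1}$. The resulting forest
arises from $s$ by replacing gaps of $X$, so it has type $\alpha(s)$. Thus $X'$ is
safe, a contradiction.
\end{proof}

For a term $\tau$ and $\equiv_k$-classes $E_1,\ldots,E_m$, let $K(\tau,\bar E)$ be
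the set of forests having a closed set with term $\tau$ and gaps $g_i\in E_i$.

\begin{lemma}\label{lem:product}
The language $K(\tau,\bar E)$ is in $\Sigma_{n+1}$.
\end{lemma}

\begin{proof}
Quantify existentially the nodes of the closed set and the parents of those that
are not roots. Being a root, and being the parent of a node, are $\Pi_1$
conditions. For a node $x$ of the set, $x\sqsubseteq y$ holds exactly when
$x\le_{\mathrm{dfs}}y$ and either $x$ is a root or its parent is a strict ancestor
of $y$. The left binary subtree of $x$ consists of its strict descendants.

So quantifier-free formulas in these parameters express that the chosen nodes are
labeled and arranged as in $\tau$, which forces them to form a closed set.
Quantifier-free formulas also define the regions between the chosen nodes, and a
$\BS1$ formula says which regions are empty. A context gap is isomorphic to the
substructure formed by its nodes and the chosen node below it, which serves as the
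hole. By relativization, $g_i\in E_i$ is therefore a $\BS n$ condition on the
parameters. Every $\BS n$ formula is equivalent to a $\Sigma_{n+1}$ formula.
\end{proof}

By Lemma~\ref{lem:safe}, every forest $s$ belongs to a language $K(\tau,\bar E)$,
with at most $B$ letters in $\tau$, all of whose members have type $\alpha(s)$.
There are finitely many such languages. Hence $L$ and its complement are finite
unions of $\Sigma_{n+1}$ languages. This proves Theorem~\ref{thm:delta}.

\section{Variations}\label{sec:var}

\subsection{Languages definable in $\Sigma_2$}

For forests without boolean combinations, one boundedness test is enough.

\begin{theorem}\label{thm:sigma2}
Separation and membership for $\Sigma_2$ and for $\Pi_2$ are decidable for regular
forest languages.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:cl}, some $\Sigma_2$ language contains $L_1$ and avoids $L_2$ if
and only if $\cl_k(L_2)$ avoids $L_1$ for some $k$. The cost MSO sentence
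\[
\exists X\,\bigl(|X|\le N\ \wedge\ \forall Y\supseteq X\ \ t[Y]\notin L_2\bigr)
\]
says that $t\notin\cl_N(L_2)$. So the languages are separable exactly when the
function it defines is bounded on $L_1$, which is decidable by
Theorem~\ref{thm:cl}. For $\Pi_2$, exchange $L_1$ and $L_2$.
\end{proof}

\subsection{Piecewise testable languages}

With no marked nodes, our method decides separation for $\BS1$. This contains the
decidability result of~\cite{bss}, and is the counterpart for forests of the
result of~\cite{gs}.

The languages fixed by $\cl_0$ are exactly those in $\Sigma_1$. Let $c^0_T(t)$ be
the supremum of the $j$ such that $t\in D_0(w)$ for all $w\in T^*$ of length at
most $j$. The proof of Proposition~\ref{prop:chains}, with $\Sigma_1$ and $\cl_0$,
shows that $T$ is $\BS1$-pointlike if and only if $c^0_T$ is unbounded. Put
\[
\Psi(f)(t)=\min_{v\in T}\ \max\{f(q):q\piece t,\ \alpha(q)=v\},\qquad\max\emptyset=0.
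\]
If $f\lesssim\Psi(f)$, then induction on $j$ gives $N_j$ such that $f(t)>N_j$
implies $t\in D_0(w)$ for all $w\in T^j$. Hence $f\lesssim c^0_T$. Conversely, let
$u$ list $T$. If $c^0_T(t)>j|T|$, then $t\in D_0(vu^j)$ for all $v\in T$, so
$\Psi(c^0_T)(t)\ge j$ by~\eqref{eq:subword}. Hence $c^0_T\lesssim\Psi(c^0_T)$, and
$c^0_T$ is regular by Theorem~\ref{thm:mono}. So $T$ is $\BS1$-pointlike exactly
when some unbounded cost MSO function satisfies $f\lesssim\Psi(f)$. Decidability
follows as in Corollary~\ref{cor:main}.

\subsection{Commutative languages}

A forest language is \emph{commutative} if it is closed under reordering siblings.
Let $\Sigma_2(<)$ and $\BS2(<)$ be the classes obtained when $\dfs$ is removed from
the signature.

\begin{theorem}
Two commutative regular languages are separable in $\BS2(<)$ if and only if they
are separable in $\BS2$, and likewise for $\Sigma_2(<)$ and $\Sigma_2$. In
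particular, membership for $\Sigma_2(<)$ and for $\BS2(<)$ is decidable.
\end{theorem}

\begin{proof}
Let $K$ be commutative. The upward closed sets in the proof of Lemma~\ref{lem:cl}
are then closed under reordering. Each is therefore defined by asking for a piece
that is some reordering of a minimal element, and this needs only $<$. So
$\cl_k(K)$ is in $\Pi_2(<)$, and in particular it is commutative. This settles
$\Sigma_2$, by the proof of Theorem~\ref{thm:sigma2}.

For $\BS2$, take $\alpha$ with $H$ commutative. By induction, all $D_k(w)$ with
$w\in H^*$ are in $\Pi_2(<)$. The partitions built in
Proposition~\ref{prop:chains} are thus in $\BS2(<)$, and so is the separator of
Fact~\ref{fact:sep}. Finally, a language defined without $\dfs$ is commutative, and
commutativity is decidable.
\end{proof}

\subsection{Tree languages}

A set $L$ of trees is definable in a class \emph{over trees} if some sentence of
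the class holds in exactly the trees of $L$, whatever it does on other forests.
This is separation of $L$ from the remaining trees. It is therefore decidable for
$\Sigma_2$, $\Pi_2$ and $\BS2$. The set of all trees is in $\Delta_2$~\cite{bs}, so
$L$ is in $\Delta_3$ over trees exactly when it is in $\Delta_3$ as a forest
language. This is decidable too.

\section{Conclusion/discussion}\label{sec:concl}

Separation on forests is now decidable up to $\BS2$, and membership up to
$\Delta_3$. The statement one would like is that every level is decidable. We have
not proved this. It would include the dot-depth problem for words, which is
open~\cite{pz26}. For forests, the first open case is membership for $\Sigma_3$.
Our method stops there because it compares gaps through the piece relation, which
is a well-quasi-order. The next level calls for comparing gaps by their $\Sigma_2$
properties, and we have no analogue of Theorem~\ref{thm:mono} for that comparison.

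Two further questions remain at the second level. The algorithm for $\BS2$ runs two
enumerations, and a complexity bound would follow from a bound on the size of
certificates and separators. Also, \cite{bss} treats the signature with closest
common ancestors, and we have not considered the second level for that signature.

\begin{thebibliography}{99}

\bibitem{bccp} D.~Barozzini, L.~Clemente, T.~Colcombet and P.~Parys.
Cost automata, safe schemes, and downward closures. ICALP 2020. arXiv:2004.12187.

\bibitem{bs} M.~Boja\'nczyk and L.~Segoufin.
Tree languages defined in first-order logic with one quantifier alternation.
\emph{Logical Methods in Computer Science} 6(4:1), 2010.

\bibitem{bss} M.~Boja\'nczyk, L.~Segoufin and H.~Straubing.
Piecewise testable tree languages.
\emph{Logical Methods in Computer Science} 8(3:26), 2012.

\bibitem{bw} M.~Boja\'nczyk and I.~Walukiewicz.
Forest algebras. In \emph{Logic and Automata: History and Perspectives},
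Amsterdam University Press, 2008.

\bibitem{cl} T.~Colcombet and C.~L\"oding.
Regular cost functions over finite trees. LICS 2010, 70--79.

\bibitem{cmm} W.~Czerwi\'nski, W.~Martens and T.~Masopust.
Efficient separability of regular languages by subsequences and suffixes.
ICALP 2013. arXiv:1303.0966.

\bibitem{gs} J.~Goubault-Larrecq and S.~Schmitz.
Deciding piecewise testable separability for regular tree languages.
ICALP 2016, LIPIcs 55, 97:1--97:15.

\bibitem{higman} G.~Higman.
Ordering by divisibility in abstract algebras.
\emph{Proc. London Math. Soc.} (3) 2, 1952.

\bibitem{kruskal} J.~B.~Kruskal.
Well-quasi-ordering, the tree theorem, and Vazsonyi's conjecture.
\emph{Trans. Amer. Math. Soc.} 95, 1960.

\bibitem{nw} C.~St.~J.~A.~Nash-Williams.
On well-quasi-ordering finite trees.
\emph{Proc. Cambridge Philos. Soc.} 59, 1963.

\bibitem{ppt} C.~Paul, E.~Protopapas and D.~M.~Thilikos.
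Graph parameters, universal obstructions, and WQO. arXiv:2304.03688, 2023.

\bibitem{pst} J.-\'E.~Pin, H.~Straubing and D.~Th\'erien.
Locally trivial categories and unambiguous concatenation.
\emph{J. Pure Appl. Algebra} 52, 1988.

\bibitem{place} T.~Place.
Separating regular languages with two quantifier alternations.
\emph{Logical Methods in Computer Science}, 2018. arXiv:1707.03295.

\bibitem{pz19} T.~Place and M.~Zeitoun.
Going higher in first-order quantifier alternation hierarchies on words.
\emph{J. ACM} 66(2), 2019.

\bibitem{pz21} T.~Place and M.~Zeitoun.
Separation for dot-depth two.
\emph{Logical Methods in Computer Science} 17(3:24), 2021.

\bibitem{pz26} T.~Place and M.~Zeitoun.
A generic characterization of Boolean polynomial closure and application to the
dot-depth hierarchy. arXiv:2612.08408, 2026.

\bibitem{sac} A.~Sankaran, B.~Adsul and S.~Chakraborty.
A generalization of the \L o\'s--Tarski preservation theorem over classes of finite
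structures. arXiv:1401.5953, 2014.

\bibitem{simon} I.~Simon.
Piecewise testable events. In \emph{Automata Theory and Formal Languages},
LNCS 33, 1975.

\end{thebibliography}

\end{document}
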